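\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\DeclareMathOperator{\Frac}{Frac}

\title[Kaplansky's theorem in any rank]{Kaplansky's theorem for valuations of any rank centered on excellent local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every valuation centered on an excellent local domain, of any rank and in any characteristic, is obtained by substituting generalized Puiseux series for the generators of the maximal ideal. The exponents lie in the $p$-divisible hull of the value group, and in general this group cannot be made smaller. We also settle Teissier's conjecture on extending a valuation to the completion with the same value group. It is true in residue characteristic zero and in dimension at most three, and false in dimension four, in both positive and mixed characteristic.
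\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

The theorem of Newton and Puiseux parametrizes a branch of a complex curve by series in one variable, and the valuation of the branch becomes an order of vanishing. For more general valuations one needs Hahn's series, whose exponents run through a well-ordered subset of an ordered group. Krull \cite{Kr} proved that the fields of such series are maximal. Kaplansky \cite{Ka} gave conditions under which a valued field has only one maximal immediate extension, and deduced his embedding theorem. Poonen \cite{Po} constructed the corresponding fields of series in mixed characteristic.

These results concern fields. For a valuation centered on a local ring $R$, one wants the embedding to be a \emph{parametrization}: it should be obtained by substituting series for the generators of the maximal ideal in every formal power series. In rank one this follows from continuity. In higher rank it does not (Remark \ref{notformal}).

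Write $\Gamma$ for the value group, $p$ for the characteristic exponent of the residue field, and $\Gamma'=\bigcup_i p^{-i}\Gamma$. San Saturnino \cite[Th\'eor\`eme 4.1]{SS} uses key polynomials to construct a parametrization with exponents in $\Gamma'$. He assumes that $R$ is complete and regular, and unramified if its characteristic is mixed. He also assumes that the residue extension is algebraic and that the valuation has rank one on the subring omitting the last variable. Stepanov \cite{St} treats real valuations and Hahn series with real exponents. Teissier considers rational valuations of equicharacteristic rings with algebraically closed residue field. He treats Abhyankar valuations in \cite{T2}. In \cite{T3} he states, for complete $R$, an embedding with exponents in $\Gamma$ itself when the semigroup of values is finitely generated or the rank is one.

A parametrization extends the valuation to a quotient of the completion $\hat R$, so a second problem is involved. Teissier conjectured that a valuation centered on an excellent local domain extends to some quotient $\hat R/H$, with $H\cap R=0$, without changing its value group (\cite[5.19]{T1}, \cite[Introduction]{HOST}). The case of rank one is classical (\cite{CG}, \cite[\S2]{HOST}). Herrera Govantes, Olalla Acosta, Spivakovsky and Teissier \cite{HOST} describe the extensions in any rank and obtain partial results. The conjecture is presented as open in the 2026 interview \cite{PP}.

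In this article we prove the following, for $R$ an excellent local domain and $\nu$ any valuation centered on $R$.
\begin{enumerate}
\item The valuation $\nu$ has a parametrization with exponents in $\Gamma'$ (Theorem \ref{main}). There is no hypothesis on the rank, the singularities, the ramification or the residue extension, and $R$ need not be complete.
\item The valuation $\nu$ extends to a quotient of $\hat R$ with value group inside $\Gamma'$. In residue characteristic zero the extension can be taken immediate, which proves Teissier's conjecture in that case (Theorem \ref{completion}).
\item The group $\Gamma'$ is optimal in both statements. For (1) this is shown by a rank one valuation of $k[[x,y,z]]$ (Theorem \ref{ex3}). For (2) it is shown by a rational valuation of a regular local ring of dimension four (Theorem \ref{ex4}), so Teissier's conjecture is false in positive and in mixed characteristic.
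\item The dimensions three and four of these examples are the least possible (Propositions \ref{dim3} and \ref{dim2}).
\end{enumerate}
Theorem \ref{ex3} also shows that the rank one statement of \cite{T3} needs an additional hypothesis in positive characteristic, such as $\Gamma=p\Gamma$. It does not affect the case of finitely generated semigroups. Our proof of (1) uses Zorn's lemma, and it does not give a term-by-term recursion as \cite{SS} does.

Section 1 defines substitution in rings of generalized series. Section 2 recalls what we need about maximal fields. Section 3 extends valuations to the completion, and Section 4 proves the embedding theorem. Section 5 constructs the two examples, and Section 6 treats low dimensions.

\medskip
\noindent\textbf{Notation.} Throughout, $(R,\m,k)$ is an excellent local domain with fraction field $K$. In Sections 3 and 4, excellence is used only through the regularity of $R\to\hat R$. We put $p=1$ if $\operatorname{char}k=0$ and $p=\operatorname{char}k$ otherwise. The residue field of a prime $P$ is $\kappa(P)$.

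Let $\nu$ be a valuation of $K$ \emph{centered on} $R$, meaning that its ring $R_\nu$ dominates $R$. Its value group is $\Gamma$ and its residue field is $k_\nu$. Abhyankar's theorem \cite{Ab} says that
\[\operatorname{rat.rk}\Gamma+\operatorname{tr.deg}(k_\nu/k)\le\dim R,\]
and that $\Gamma$ is finitely generated if equality holds. In particular $\nu$ has finite rank.

If $\nu$ is not trivial, let $\Delta$ be the largest proper convex subgroup of $\Gamma$. Then $\nu$ is composed of a rank one valuation $\nu_1$, with group $\Gamma/\Delta$ and residue field $\kappa_1$, and a valuation $\bar\nu$ of $\kappa_1$, with group $\Delta$. The prime $P=\{f\in R:\nu_1(f)>0\}$ is nonzero. For $0\ne f\in P$, the multiples of $\nu(f)$ are cofinal in $\Gamma'$.

An \emph{extension of $\nu$ to the completion} is a pair $(H,\hat\nu)$, where $H$ is a prime of $\hat R$ with $H\cap R=0$ and $\hat\nu$ is a valuation centered on $\hat R/H$ extending $\nu$. We write $\hat\Gamma$ for its group and put $\hat\nu=\infty$ on $H$. An extension of valuations is \emph{immediate} if it changes neither the group nor the residue field. A \emph{local blow-up} of $R$ is the localization, at the center of $\nu$, of a finitely generated $R$-subalgebra of $R_\nu$.

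Suppose the group and the residue field of a valued field $E$ are given as subobjects of those of a valued field $M$. An embedding $E\to M$ is called \emph{valued} if it induces these two inclusions. An embedding of a domain is valued if its extension to the fraction field is.

\section{Rings of generalized series and substitution}

Let $\kappa$ be an algebraically closed field and $G$ an ordered abelian group. For a ring $\Lambda$, let $\Lambda[[t^G]]$ be the ring of series $\sum_{\gamma\ge0}a_\gamma t^\gamma$ with $a_\gamma\in\Lambda$ and well-ordered support.

\begin{defi}
In equal characteristic put $\Lambda=\kappa$ and $A_G=\kappa[[t^G]]$. In mixed characteristic let $\Lambda=W(\kappa)$ be the ring of Witt vectors, fix a positive element $v(p)\in G$, and put
\[A_G=\Lambda[[p^G]]=\Lambda[[t^G]]/\mathcal N.\]
Here $\mathcal N$ is the ideal of series with $\sum_{n\in\Z}a_{\gamma+nv(p)}p^n=0$ for all $\gamma\in G$. We call $A_G$ a \textbf{Mal'cev--Neumann ring}.
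\end{defi}

By \cite[\S\S3--5]{Po}, $A_G$ is the ring of a valuation $v$ with group $G$ and residue field $\kappa$, and its fraction field is maximal. In mixed characteristic $t^{v(p)}=p$ in $A_G$, and every element has a unique expansion $\sum[a_\gamma]t^\gamma$ with Teichm\"uller coefficients. Its value is the least exponent of this expansion.

Let $\xi=(\xi_1,\dots,\xi_n)$ be elements of the maximal ideal of $A_G$, represented by series with positive exponents. By Neumann's lemma \cite{Ne}, the union of the supports of the monomials $\xi^\alpha$ is well ordered, and each exponent occurs in only finitely many of them. Substitution therefore defines a local homomorphism
\[\Lambda[[X_1,\dots,X_n]]\longrightarrow A_G,\qquad F\longmapsto F(\xi).\]
It does not depend on the representatives, because $F(X)-F(Y)$ lies in the ideal generated by the $X_i-Y_i$. It is compatible with enlarging $G$.

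\begin{defi}
The image of this homomorphism is denoted $\Lambda[[\xi]]$. It is a complete noetherian local domain dominated by $A_G$.
\end{defi}

\begin{rem}\label{notformal}
In rank at least two, a valued embedding need not be a substitution. Let $k$ have characteristic zero, and let $D\neq0$ be a derivation of $k((x))$ vanishing on $k(x)$. The map
\[\sum_j a_j(x)y^j\longmapsto\sum_{i,j}\frac{D^ia_j}{i!}\,y^{i+j}\]
embeds $k[[x,y]]$ in $k((x))((y))$ and preserves the lexicographic valuation. It fixes $k$, $x$ and $y$, but it is not the inclusion.
\end{rem}

\section{Reminders on maximal fields}

A valued field, or its valuation ring, is \emph{maximal} if it has no proper immediate extension. In this section $p$ is the characteristic exponent of the residue field. We use the following classical facts; see also \cite{Wa}.
\begin{itemize}
\item[(M1)] Given extensions $G$ of its group and $\kappa$ of its residue field, a valued field has a maximal extension with group $G$ and residue field $\kappa$ (\cite{Kr}, \cite[\S2]{Ku}).
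\item[(M2)] A valued field is maximal if and only if every chain of balls has a common point \cite[Theorem 4]{Ka}. A maximal field is complete, henselian and defectless. The quotient of a maximal valuation ring by a prime is maximal.
\item[(M3)] A field with algebraically closed residue field and $p$-divisible group has a unique maximal immediate extension, up to isomorphism over it \cite[Theorem 5]{Ka}.
\item[(M4)] If $E$ has no proper immediate algebraic extension, then every immediate extension $E(y)$ embeds over $E$ in every maximal extension of $E$ \cite[Theorems 1--4]{Ka}.
\item[(M5)] The degree of a finite immediate extension of a henselian field is a power of $p$ (Ostrowski).
\end{itemize}

The next two statements are standard consequences of these facts. We prove them in the form in which they will be used.

\begin{lem}\label{roots}
Let $M$ be a maximal field with ring $V$, perfect residue field $\kappa$ and $p$-divisible group $G$.
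\begin{enumerate}
\item If $p>1$, the Frobenius map of $V/pV$ is surjective.
\item If $\kappa$ is algebraically closed and $\ell$ is a prime number, every $a\in M^*$ with $v(a)\in\ell G$ is an $\ell$-th power.
\item If $p=1$, every subfield of $M$ has a maximal immediate extension inside $M$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose $a\in V$ is not a $p$-th power modulo $pV$. Then $\gamma_b=v(a-b^p)<v(p)$ for all $b\in V$. Since $c^p-b^p\equiv(c-b)^p$ modulo $p$,
\[\{c\in V:\gamma_c\ge\gamma_b\}=\{c\in V:v(c-b)\ge\gamma_b/p\}.\]
These balls form a chain, so they have a common point $c$, and $\gamma_c$ is the largest of the $\gamma_b$. The hypotheses on $G$ and $\kappa$ give $d\in V$ with $v(a-c^p-d^p)>\gamma_c$. Then $\gamma_{c+d}>\gamma_c$, a contradiction.

(2) For $\ell\neq p$ this is Hensel's lemma. If $a$ is not a $p$-th power, $X^p-a$ defines an extension of degree $p$. It has no defect and no residue extension, so its ramification index is $p$. This is impossible because $G=pG$.

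(3) By Zorn's lemma, take an immediate extension $E$ of the subfield that cannot be enlarged immediately inside $M$. It is henselian, so by (M5) it has no proper immediate algebraic extension. By (M4) it is maximal.
\end{proof}

\begin{prop}\label{relative}
Let $M$ be a maximal field with algebraically closed residue field $\kappa$ and $p$-divisible group $G$. Let $E\subset L$ be valued fields whose groups lie in $G$ and whose residue fields lie in $\kappa$. Every valued embedding $E\to M$ extends to a valued embedding $L\to M$.
\end{prop}

\begin{proof}
By (M1) we may assume that $L$ is maximal with group $G$ and residue field $\kappa$. By Zorn's lemma we may assume that the embedding has no valued extension to a larger subfield of $L$. Then $E$ is henselian. Let $\kappa_0$ be its residue field and $G_0$ its group.

If $\alpha\in\kappa$ is transcendental over $\kappa_0$, any lifts of $\alpha$ to $L$ and to $M$ generate the Gauss extension of $E$, and the embedding extends. If $\alpha\notin\kappa_0$ is separable algebraic over $\kappa_0$, a monic lift of its minimal polynomial has a root with residue $\alpha$ in both fields, and again the embedding extends. So $\kappa/\kappa_0$ is purely inseparable.

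It follows that any extension of the embedding to an algebraic extension of $E$ in $L$ is valued. Indeed, it preserves the valuation ring because $E$ is henselian. The maps it induces on a torsion extension of $G_0$ and on a purely inseparable extension of $\kappa_0$ can only be the inclusions.

Let $\ell$ be prime and $a\in E^*$ with $v(a)\in\ell G$. By Lemma \ref{roots}(2), $X^\ell-a$ has a root in $L$ and in $M$. So it is reducible over $E$, and $a$ is an $\ell$-th power in $E$. Hence $\kappa_0$ is perfect, so $\kappa_0=\kappa$, and $G/G_0$ is torsion-free. If there were $\gamma\in G\setminus G_0$, elements of value $\gamma$ in $L$ and in $M$ would generate isomorphic extensions of $E$, with residue field $\kappa$ and group $G_0\oplus\Z\gamma$. So $G_0=G$.

Now $L$ and $M$ are maximal immediate extensions of $E$, and (M3) applies.
\end{proof}

\section{Extension of a valuation to the completion}

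The idea is to map $\hat R$ into a maximal valuation ring containing $R_\nu$, one rank at a time. Each step uses Grothendieck's theorem on formal smoothness \cite[$0_{\rm IV}$, 19.7.1 and 22.5.8]{EGA}, in the following form.
\begin{itemize}
\item[(FS)] Let $B_0\to(B,\mathfrak n)$ be a flat local homomorphism of noetherian local rings with geometrically regular closed fibre. Let $D$ be a $B_0$-algebra and $I\subset D$ an ideal of square zero. Every $B_0$-homomorphism $B\to D/I$ that kills a power of $\mathfrak n$ lifts to a $B_0$-homomorphism $B\to D$.
\end{itemize}

\begin{lem}\label{coeff}
Let $D$ be a henselian local ring containing a field $E$. If $E$ has positive characteristic, assume that the Frobenius map of $D$ is surjective. Then $E$ is contained in a coefficient field of $D$.
\end{lem}

\begin{proof}
We may assume that $E$ is a maximal subfield of $D$. It is perfect: in characteristic $p$, an element $b\in E\setminus E^p$ has a $p$-th root $c\in D$, and $E[c]\simeq E[X]/(X^p-b)$ would be a larger field. A lift of a residue transcendental over $E$ would also give a larger field. So would a residue that is algebraic over $E$ and not in $E$, by Hensel's lemma. Hence $E$ maps onto the residue field.
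\end{proof}

\begin{prop}\label{lift}
Let $V$ be a maximal valuation ring of finite rank, with perfect residue field and $p$-divisible group, and let $\phi:R\to V$ be a local homomorphism.
\begin{enumerate}
\item Suppose $V$ is not a field, and let $\p$ be its prime of height one. Every homomorphism $\bar\psi:\hat R\to V/\p$ extending $\phi\bmod\p$ lifts to a homomorphism $\psi:\hat R\to V$ extending $\phi$.
\item The homomorphism $\phi$ extends to $\hat R$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The ring $V_1=V_\p$ is a complete valuation ring of rank one, hence henselian. Its maximal ideal is $\p$ and its residue field is $L=\Frac(V/\p)$. Put $Q=\ker\bar\psi$ and $Q_0=Q\cap R$. Since $R$ is excellent, (FS) applies to $B_0=R_{Q_0}\to B=\hat R_Q$. The map $\phi$ makes $V_1$ a $B_0$-algebra, and $\bar\psi$ embeds $\kappa(Q)$ in $L$.

Let $J=\phi(Q_0)V_1$. It is a finitely generated ideal contained in $\p$, so $V_1=\varprojlim V_1/J^n$. The henselian ring $V_1/J$ contains the field $\kappa(Q_0)$. If this field has positive characteristic, then $p\in J$. In that case $V_1/J$ is a quotient of a localization of $V/pV$, and its Frobenius map is surjective by Lemma \ref{roots}(1). In all cases Lemma \ref{coeff} gives a section $L\to V_1/J$ over $\kappa(Q_0)$. We obtain a $B_0$-homomorphism
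\[\psi_1:B\longrightarrow\kappa(Q)\longrightarrow L\longrightarrow V_1/J.\]

Any lift $\psi_n:B\to V_1/J^n$ of $\psi_1$ maps $Q$ into $J/J^n$, and so kills $Q^n$. By (FS) it lifts to $V_1/J^{n+1}$. In the limit we get a $B_0$-homomorphism $\psi:B\to V_1$ whose reduction modulo $\p$ agrees with $\bar\psi$ on $\hat R$. Since $V$ is the inverse image of $V/\p$ in $V_1$, we have $\psi(\hat R)\subset V$.

(2) If $V$ is a field, $\phi$ factors through $k=\hat R/\m\hat R$. Otherwise $V/\p$ satisfies the same hypotheses and has smaller rank. We conclude by induction and (1).
\end{proof}

Any extension of $\phi$ to $\hat R$ is local, because $\m$ generates the maximal ideal of $\hat R$.

\begin{thm}\label{completion}
Let $\nu$ be a valuation centered on an excellent local domain $R$.
\begin{enumerate}
\item There is an extension $(H,\hat\nu)$ of $\nu$ to the completion with $\hat\Gamma\subset\Gamma'$ and with $k_{\hat\nu}$ purely inseparable over $k_\nu$. In particular it is immediate if $\operatorname{char}k=0$.
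\item If $\operatorname{char}k=0$, it can be chosen with the following further property. For every convex subgroup $\Psi\subset\Gamma$ and every $f\in\hat R$ with $\hat\nu(f)\in\Psi$, there are $a,b\in R$ with $\nu(a),\nu(b)\in\Psi$ and $\hat\nu(bf-a)>\nu(a)$.
\end{enumerate}
\end{thm}

In the terminology of \cite{HOST}, (2) says that $\operatorname{gr}_{\hat\nu}(\hat R/H)$ is \emph{scalewise birational} over $\operatorname{gr}_\nu R$.

\begin{proof}
(1) By (M1), $K$ has a maximal extension with group $\Gamma'$ whose residue field is the perfect closure of $k_\nu$. Let $V$ be its ring. Proposition \ref{lift} extends $R\subset V$ to $\psi:\hat R\to V$. Take $H=\ker\psi$ and $\hat\nu=v\circ\psi$.

(2) We show, by induction on the rank of $V$, that when $p=1$ the extension $\psi$ in Proposition \ref{lift}(2) can be chosen to satisfy:
\begin{itemize}
\item[$(*)$] for every prime $\q$ of $V$, the fraction field of the image of $\hat R$ in $V/\q$ is an immediate extension of that of the image of $R$.
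\end{itemize}
By Lemma \ref{roots}(3), $\Frac V$ contains a maximal immediate extension of $\Frac\phi(R)$. Its ring $V_0$ has rank at most that of $V$, and $(*)$ for $V_0$ implies $(*)$ for $V$. So assume $V=V_0$. Then $(*)$ holds at $\q=0$ for every $\psi$. If $V$ is not a field, choose $\bar\psi:\hat R\to V/\p$ by induction and lift it by Proposition \ref{lift}(1). This gives $(*)$ at all nonzero primes.

Apply this to the ring $V$ of (1), and let $\q$ correspond to $\Psi$. The image of $f$ in $V/\q$ is nonzero. By $(*)$ it has the same initial form as the image of some $a/b$ with $a,b\in R\setminus\q$. This is the assertion.
\end{proof}

\section{Kaplansky's embedding theorem}

Let $\kappa$ be an algebraic closure of $k_\nu$. Put
\[A_R=A_{\Gamma'}=\begin{cases}\kappa[[t^{\Gamma'}]]&\text{if }\operatorname{char}K=\operatorname{char}k,\\ W(\kappa)[[p^{\Gamma'}]]&\text{otherwise, with }v(p)=\nu(p).\end{cases}\]
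Choose a coefficient ring $C\subset\hat R$. It is a field in the first case and a Cohen ring in the second. Fix a local homomorphism $C\to\Lambda$ lifting $k\subset\kappa$ \cite[\S29]{Ma}. Through it we can substitute elements of the maximal ideal of $A_R$ in series with coefficients in $C$.

\begin{thm}\label{main}
Let $R$ be an excellent local domain, let $u_1,\dots,u_n$ generate $\m$, and let $\nu$ be any valuation centered on $R$. There are series $\xi_1,\dots,\xi_n$ in the maximal ideal of $A_R$ such that
\[F(u_1,\dots,u_n)\longmapsto F(\xi_1,\dots,\xi_n),\qquad F\in C[[X_1,\dots,X_n]],\]
is a well-defined homomorphism $\hat R\to A_R$ whose restriction $\iota$ to $R$ is a valued embedding. In particular $\nu(f)=v(\iota(f))$ for all $f\in R$.
\end{thm}

We first treat complete rings. We parametrize a subring $T$ of power series over which $R/P$ is finite, and then show that every valued extension to $R$ is a parametrization.

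\begin{prop}\label{complete}
Suppose $R$ is complete, and let $\kappa$ be any algebraically closed field containing $k_\nu$. There is a valued embedding $\iota:R\to A_{\Gamma'}$ such that $\iota(F(y))=F(\iota(y))$ for every tuple $y=(y_1,\dots,y_n)$ in $\m$ and every $F\in C[[Y_1,\dots,Y_n]]$.
\end{prop}

\begin{proof}
We use induction on $\dim R$, in both characteristic cases together. In dimension zero $R=k$ and there is nothing to prove. Otherwise let $P\neq0$ be the center of $\nu_1$.

Choose $x_1,\dots,x_e\in\m$ as follows. If $R/P$ contains a field, they form a system of parameters of $R/P$. If not, they form one together with $p$. Put $T=C[[X_1,\dots,X_e]]$ and map $X_i$ to $x_i$. By Cohen's structure theory \cite[\S29]{Ma}, $R/P$ is finite over $T$. The kernel of $T\to R/P$ is zero, except when $C$ is a Cohen ring and $p\in P$, in which case it is $pT$. In every case $T\to R$ is injective, and we regard $T$ as a subring of $R$.

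\smallskip
\emph{Step 1: there is a valued embedding $T\to A_{\Gamma'}$ of the form $F\mapsto F(\xi)$.}
If $T\cap P=0$, then $\dim T=\dim R/P<\dim R$. We apply the induction hypothesis to $\nu|_T$ and enlarge the group of exponents.

Suppose $T\cap P=pT$. The ring $T/pT=k[[X]]\subset R/P$ has dimension less than $\dim R$ and carries the valuation $\bar\nu$. By induction it has a valued embedding $\bar F\mapsto\bar F(\bar\xi)$ in $\kappa[[t^{\Delta'}]]$, where $\Delta'=\bigcup_i p^{-i}\Delta$.

Reducing the coefficients modulo $p$ and discarding the exponents outside $\Delta'$ defines a homomorphism $\Lambda[[t^{\Gamma'}]]\to\kappa[[t^{\Delta'}]]$. It kills $\mathcal N$. Indeed, for $0\le\gamma\in\Delta'$ we have $\gamma<v(p)$, so the relation $\sum_{n\geq0}a_{\gamma+nv(p)}p^n=0$ holds and gives $a_\gamma\in p\Lambda$. We obtain a surjection
\[\rho:A_{\Gamma'}\longrightarrow\kappa[[t^{\Delta'}]]\]
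that commutes with substitution. If $\rho(g)\ne0$, then $g$ and $\rho(g)$ have the same value and the same leading coefficient in $\kappa$.

Choose $\xi_i$ with $\rho(\xi_i)=\bar\xi_i$. For $F\in T\setminus pT$,
\[v(F(\xi))=v(\bar F(\bar\xi))=\bar\nu(\bar F)=\nu(F).\]
Every nonzero element of $T$ is such an $F$ times a power of $p$, so the substitution preserves values. An element of $\Frac T$ of value zero is a quotient of two such series, so residues are preserved as well.

\smallskip
\emph{Step 2: extension to $R$.}
By Proposition \ref{relative}, the embedding of Step 1 extends to a valued embedding $\iota:K\to\Frac A_{\Gamma'}$. It maps $R$ into $A_{\Gamma'}$.

\smallskip
\emph{Step 3: $\iota$ commutes with substitution.}
Given $y_1,\dots,y_n\in\m$, consider the two homomorphisms from $U=C[[X,Y]]$ to $A_{\Gamma'}$ defined by
\[\alpha(F)=\iota(F(x,y)),\qquad\beta(F)=F(\xi,\iota(y)).\]
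By Step 1 they agree on $T[Y]$. Since $R/P$ is finite over $T$, there are monic polynomials $h_j\in T[Y_j]$ with $h_j(y_j)\in P$. For every $m\geq1$, Weierstrass division gives
\[U=T[Y]+(h_1^m,\dots,h_n^m)U.\]
As $\alpha(h_j)=\beta(h_j)=\iota(h_j(y_j))$, it follows that for every $F\in U$ and every $m$,
\[v(\alpha(F)-\beta(F))\ge m\min_j\nu(h_j(y_j)).\]
These bounds are infinite or cofinal in $\Gamma'$. Hence $\alpha=\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $(H,\hat\nu)$ as in Theorem \ref{completion}(1). The complete domain $\hat R/H$ has the same characteristic as $R$, and $C$ is a coefficient ring of it. The $p$-divisible hull of $\hat\Gamma$ is $\Gamma'$, and $k_{\hat\nu}$ embeds in $\kappa$ over $k_\nu$. Apply Proposition \ref{complete} to $\hat R/H$, and let $\xi_i$ be the image of $u_i$.
\end{proof}

One parametrization serves for all local blow-ups at once.

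\begin{coro}\label{tree}
There are extensions of $\nu$ to the completions of all the local blow-ups of $R$, compatible with the maps between these completions, whose groups all lie in $\Gamma'$. If $\operatorname{char}k=0$, these groups all equal $\Gamma$.
\end{coro}

\begin{proof}
Let $R'$ be the localization of $R[a_1,\dots,a_m]\subset R_\nu$. Write $\iota(a_j)=c_j+\eta_j$ with $c_j\in\Lambda$ and $v(\eta_j)>0$. Then $\iota$ maps $R'$ locally into the complete noetherian local ring $\Lambda[[\xi,\eta]]$, so it extends uniquely by continuity to $\hat R'\to\Lambda[[\xi,\eta]]$. Any two rings $\Lambda[[\zeta]]$ are dominated by a third, so uniqueness gives the compatibility.
\end{proof}

\begin{rem}
Conjecture 1.11 of \cite{HOST} (arXiv numbering) asks for the property of Theorem \ref{completion}(2) on all local blow-ups simultaneously. This fails in every characteristic.

Value $k(x,y,s,u)$ lexicographically: first by the order in $u$, then by the order in $s$, then by the order in $x$ after substituting a transcendental series $y=\varphi(x)\in xk[[x]]$. Consider the local rings at the center of
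\[k[x,y,u,us]\qquad\text{and}\qquad k[x,y+s,u,us].\]
Both are local blow-ups of that of $k[x,u,us,uy]$, and both are dominated by that of $k[x,y,s,u]$. Let $\Psi$ be the convex subgroup generated by $\nu(s)$. On either ring, the values lying in $\Psi$ are multiples of $\nu(x)$.

For compatible extensions, $y-\varphi(x)$ and $y+s-\varphi(x)$ both have values above all multiples of $\nu(x)$. They differ by $s$, so one of them has its value in $\Psi\setminus\Z\nu(x)$. The property fails for the corresponding ring.
\end{rem}

\section{Optimality results}

Both examples rest on one mechanism. An element is approximated by $r$-th powers, for larger and larger powers $r$ of $p$, with errors whose values decrease and are not divisible by $r$.

We first construct this in an infinite algebraic extension, then recover it in a finitely generated field by the following lemma. It is a variant of Kuhlmann's realization of countable extensions inside the henselization of a rational function field \cite{Ku}.

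\begin{lem}\label{dense}
Let $L_0\subset L_1\subset\cdots$ be fields, with each $L_n$ a finite simple extension of $L_0$. Let $v$ be a rank one valuation of $L=\bigcup L_n$, and $\hat L$ the completion. There is $z\in\hat L$ with $v(z)>0$ such that $L_0(z)$ is dense in $\hat L$.
\end{lem}

\begin{proof}
Write $L_n=L_0(a_n)$ and regard $v$ as real valued. For $n,m\in\mathbb N$, the set
\[U_{n,m}=\{z\in\hat L: v(h(z)-a_n)>m\text{ for some }h\in L_0[X]\}\]
is open. Let $b\in L$. The field $L_0(a_n,b)$ lies in a finite simple extension of $L_0$, so it has finitely many intermediate fields. Hence $L_0[b+ca_n]=L_0(a_n,b)$ for all but finitely many $c\in L_0$, and then $b+ca_n\in U_{n,m}$. Taking $c$ small shows that $U_{n,m}$ is dense.

By Baire's theorem some $z$ with $v(z)>0$ lies in all the $U_{n,m}$. The closure of $L_0(z)$ is then a field containing every $a_n$.
\end{proof}

\begin{thm}\label{ex3}
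Let $k$ be an algebraically closed field of characteristic $p>0$ and $\theta$ a positive irrational number. There is a rank one valuation $\nu$ centered on $R=k[[x,y,z]]$, with $k_\nu=k$ and $\Gamma=\Z[1/p]+\Z\theta$, which has the following property. If $G\supset\Gamma$ is an ordered group, $\kappa$ is a field, and $\nu$ is induced by an embedding $R\to\kappa[[t^G]]$, then $G\supset\Gamma'$. In particular $\nu$ is not induced by any embedding in $k[[t^\Gamma]]$.
\end{thm}

\begin{proof}
Put $r_0=1$. For $n\ge0$, choose a power $q_n\geq p^{n+1}$ of $p$ and set
\[r_{n+1}=q_nr_n,\qquad a_n=\lfloor r_{n+1}\theta\rfloor,\qquad\delta_n=r_n\theta-a_n/q_n.\]
Then $0<\delta_n<1/q_n$. Taking each $q_n$ large enough, we make the sequence $(\delta_n)$ strictly decreasing.

Give the rational function field $L_n=k(x_n,y)$ the monomial valuation with $v(x_n)=1/r_n$ and $v(y)=\theta$. Embed $L_n$ in $L_{n+1}$ by
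\[x_n=x_{n+1}^{q_n}(1+\epsilon_n),\qquad\epsilon_n=y\,x_{n+1}^{-a_n}.\]
We have $v(\epsilon_n)=\delta_n/r_n>0$, so the right side has value $1/r_n$. Since $1/r_n$ and $\theta$ are rationally independent, this is an embedding of valued fields. Each $L_n=L_0(x_n)$ is finite over $L_0$. The union $L$ has group $\Gamma$ and residue field $k$.

With $x=x_0$, induction gives $x=x_{n+1}^{r_{n+1}}\prod_{i=0}^n(1+\epsilon_i^{r_i})$. As $v(\epsilon_i^{r_i})=\delta_i$, we get
\begin{equation}\label{approx}
v\bigl(x-x_{n+1}^{r_{n+1}}\bigr)=1+\delta_n.
\end{equation}

Take $z$ as in Lemma \ref{dense}. Evaluation at $(x,y,z)$ maps the power series ring in three variables to $\hat L$. The fraction field of the image is dense, so it has group $\Gamma$ and residue field $k$. The group $\Gamma$ has rational rank two and is not finitely generated. By Abhyankar's theorem the image has dimension at least three, so evaluation is injective. This defines $\nu$ on $R$. By density and \eqref{approx}, there are $g_n\in K$ with
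\[\nu\bigl(x-g_n^{r_{n+1}}\bigr)=1+\delta_n.\]

Let $\iota:K\to\kappa((t^G))$ induce $\nu$, and suppose $G\not\supset\Gamma'$. Then $\theta\notin q_nG$ for all large $n$. Since $\Z[1/p]\subset r_{n+1}G$, this says that $1+\delta_n\notin r_{n+1}G$. In characteristic $p$, the support of $\iota(g_n)^{r_{n+1}}$ lies in $r_{n+1}G$. So the exponent $1+\delta_n$, which occurs in $\iota(x)-\iota(g_n)^{r_{n+1}}$, must occur in $\iota(x)$. The support of $\iota(x)$ thus contains an infinite decreasing sequence, a contradiction.
\end{proof}

\begin{rem}
In mixed characteristic, the classical Artin--Schreier expansion shows that $\Gamma'$ is needed already in dimension one. Let $v(p)=1$ and $x^p-x=1/p$. Then $W(k)[1/x]$ is a discrete valuation ring with group $\frac1p\Z$. Suppose $x\in\Frac A_G$. By induction on $n$, the element $x_n=x-\sum_{i=1}^nt^{-1/p^i}$ is defined and satisfies $x_n^p-x_n\equiv t^{-1/p^n}$ modulo $A_G$, so that $v(x_n)=-1/p^{n+1}\in G$. Hence $G\supset\Z[1/p]$.
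\end{rem}

\begin{thm}\label{ex4}
Let $O$ be an excellent discrete valuation ring with uniformizer $s$ and perfect residue field $k$ of characteristic $p>0$, for instance $k[s]_{(s)}$ or $\Z_{(p)}$. Let $R=O[x,y,z]_{(s,x,y,z)}$. There is a rank two valuation $\nu$ centered on $R$, with $k_\nu=k$ and $\Gamma\ne\Gamma'$, such that every extension of $\nu$ to the completion with $\hat\Gamma\subset\Gamma\otimes\Q$ satisfies $\hat\Gamma\supset\Gamma'$. In particular no extension has value group $\Gamma$.
\end{thm}

\begin{proof}
\emph{Construction of $\nu$.} Fix a prime $\ell\ne p$. Put $q_n=p^{n+1}$, $r_0=1$ and $r_{n+1}=q_nr_n$. Choose integers $0=m_0<m_1<\cdots$ such that
\[\delta_n=r_n\ell^{-m_{n+1}}\]
decreases strictly to zero. All the $\delta_n$ are less than $1$.

Normalize $v(s)=1$ and let $s_n=s^{1/\ell^{m_n}}$ be compatible roots of $s$. Give $L_n=(\Frac O)(s_n)(x_n,y_n)$ the Gauss valuation in the variables $x_n,y_n$. Embed $L_n$ in $L_{n+1}$ by
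\[x_n=x_{n+1}^{q_n}+s_{n+1}x_{n+1},\qquad y_n=y_{n+1}^{q_n}+s\,y_{n+1}.\]
The residues of the right sides are algebraically independent over $k$, so the valuations are compatible. These extensions are finite and separable, so each $L_n$ is simple over $L_0$. Put $x=x_0$ and $y=y_0$. The union $L$ has group $\Z[1/\ell]$, and its residue field is the perfect closure of $k(\bar x,\bar y)$.

Modulo $s$, the valuation ring of $L$ has characteristic $p$, and induction gives
\[y\equiv y_{n+1}^{r_{n+1}},\qquad x\equiv x_{n+1}^{r_{n+1}}+\sum_{i=0}^n(s_{i+1}x_{i+1})^{r_i}.\]
The $i$-th term of the sum has value $\delta_i$.

Take $z$ as in Lemma \ref{dense}. The group of $L_0(z)$ is not discrete, so $z$ is transcendental over $L_0$ and $L_0(z)=K$. Let $\nu_1=v|_K$. It has the same group and residue field as $L$. By density there are $g_n,h_n$ in the valuation ring of $\nu_1$ with
\begin{equation}\label{approx2}
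\nu_1\bigl(x-g_n^{r_{n+1}}\bigr)=\delta_n,\qquad\nu_1\bigl(y-h_n^{r_{n+1}}\bigr)\ge1.
\end{equation}

Choose $\varphi\in\tau k[[\tau]]$ transcendental over $k(\tau)$. The substitution $\bar x=\varphi(\tau)$, $\bar y=\tau$ defines a discrete valuation of $k(\bar x,\bar y)$. It extends uniquely to a valuation $\bar\nu$ of the perfect closure, with residue field $k$. Let $\nu$ be composed of $\nu_1$ and $\bar\nu$. It is centered on $R$, and
\[\Delta=\Z[1/p]\,\nu(y),\qquad\Gamma/\Delta=\Z[1/\ell].\]
In particular $\Gamma\ne\Gamma'$.

\smallskip
\emph{Extensions to the completion.} Let $(H,\hat\nu)$ be an extension with $\hat\Gamma\subset\Gamma\otimes\Q$. Put $\hat\Delta=\hat\Gamma\cap(\Delta\otimes\Q)$. Let $\hat\nu_1$ be the coarsening of $\hat\nu$ with group $G=\hat\Gamma/\hat\Delta\subset\Q$. It extends $\nu_1$ and is nonnegative on $\hat R=\hat O[[x,y,z]]$.

Lift $\varphi$ to a series $\Phi\in O[[y]]$, and let $\Phi_{<N}$ be its part of degree less than $N$. Both $x-\Phi_{<N}$ and $\Phi-\Phi_{<N}$ have value at least $N\nu(y)$. Hence $\hat\nu(x-\Phi)$ exceeds every element of $\hat\Delta$, and
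\[\delta=\min\{1,\hat\nu_1(x-\Phi)\}>0.\]

Fix $n$ with $\delta_n<\delta$ and write $r=r_{n+1}$. We compute in the valuation ring of $\hat\nu_1$, modulo the elements of value at least $\delta$. This quotient has characteristic $p$, and $s$ vanishes in it. Since $k$ is perfect, $\varphi=\sum_{i<r}\varphi_i^r\tau^i$ with $\varphi_i\in k[[\tau]]$. Lift $\varphi_i$ to $\Phi_i\in O[[y]]$. By \eqref{approx2},
\[x\equiv\Phi\equiv\sum_{i<r}\Phi_i^ry^i\equiv w^r,\qquad\text{where }w=\sum_{i<r}\Phi_ih_n^i.\]
Thus $(w-g_n)^r\equiv x-g_n^r$. The right side has value $\delta_n<\delta$, so
\[\hat\nu_1(w-g_n)=\frac{\delta_n}{r}=\frac1{q_n\ell^{m_{n+1}}}.\]
Hence $1/q_n\in G$ for all large $n$, and $G\supset\Z[1/p]+\Z[1/\ell]=\Z[1/p\ell]$.

Finally let $\gamma\in\Gamma$ and let $q$ be a power of $p$. By what precedes, $\gamma-q\eta\in\hat\Delta$ for some $\eta\in\hat\Gamma$. There is an integer $c$ prime to $p$ with $c(\gamma-q\eta)\in\Delta=q\Delta$. So $c\gamma\in q\hat\Gamma$, and therefore $\gamma\in q\hat\Gamma$. This proves $\hat\Gamma\supset\Gamma'$.
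\end{proof}

\section{Results in low dimension}

A local blow-up $R'$ of $R$ is excellent, has $\dim R'\le\dim R$, and comes with a map $\hat R\to\hat R'$. An immediate extension of $\nu$ to the completion of $R'$ therefore gives one for $R$. Likewise a parametrization of $R'$ gives one of $R$ when the coefficient fields agree, because substitutions compose.

\begin{prop}\label{dim3}
If $\dim R\le3$, then $\nu$ has an immediate extension to the completion, in every characteristic.
\end{prop}

\begin{proof}
We use induction on $\dim R$, the case of a field being trivial. By Abhyankar's inequality for $R_P$, the extension $\kappa_1/\kappa(P)$ has finite transcendence degree. Adjoin to $R$ lifts in $R_\nu$ of a suitable transcendence basis, and normalize. We may thus assume that $R$ is normal and that $\kappa_1$ is algebraic over $\kappa(P)$. Since $P\neq0$ and $\dim R\le3$, one of the following cases occurs.

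\smallskip
\emph{Case 1: $P=\m$.} The inclusion $R\subset R_\nu$ is continuous. It extends to a map from $\hat R$ to the completion of $R_\nu$, which is an immediate extension.

\smallskip
\emph{Case 2: $P$ has height one.} Then $R_P$ is the ring of $\nu_1$ and $\kappa_1=\kappa(P)$. Let $\pi$ be a uniformizer of $R_P$. By induction, $\bar\nu$ has an immediate extension centered on $\hat R/Q$ for some prime $Q$ over $P$. Put $B=\hat R_Q$. The ring $B/\pi B$ is regular, so $B$ has a regular system of parameters $\pi,z_1,\dots,z_c$. The quotient $B/(z_1,\dots,z_c)$ is a discrete valuation ring with uniformizer $\pi$ and residue field $\kappa(Q)$. Composing its valuation with that of $\kappa(Q)$ gives the required extension.

\smallskip
\emph{Case 3: $\dim R/P=1$.} Now $\bar\nu$ has rank one. As in Case 1 we get a map from $\hat R$ to the completion $\hat\kappa_1$. Its kernel $Q$ lies over $P$, so it is minimal over $P\hat R$. Put $B=\hat R_Q$. By excellence, $B/PB=\kappa(Q)$ is a separable extension of $\kappa(P)$. The compositum $L=\kappa(Q)\kappa_1\subset\hat\kappa_1$ is an immediate extension of $\kappa_1$.

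Let $O$ be the ring of $\nu_1$ and write $PO=\pi O$. Let $D$ be the localization of $B\otimes_{R_P}O$ at the kernel of its map onto $L$. It is faithfully flat over $O$.

Let $E$ be the separable closure of $\kappa(P)$ in $\kappa_1$. The maximal ideal of $O/\pi O$ is nil, so $E$ lifts to $O/\pi O$ over $\kappa(P)$. The field $E_1=\kappa(Q)E$ is a localization of the reduced zero-dimensional ring $\kappa(Q)\otimes_{\kappa(P)}E$, and it is separable over $E$. As $\kappa_1/E$ is purely inseparable, $E_1\otimes_E\kappa_1=L$. So $E_1\otimes_E(O/\pi O)$ is local with residue field $L$, and
\[D/\pi D=E_1\otimes_E(O/\pi O).\]

Expand a nonzero element of this ring in a basis of $E_1/E$, and factor out a coefficient of least value. What remains has nonzero image in $L$, so it is a unit. Hence every element of $D\setminus\pi D$ has the form $cu+\pi d$, with $c\in O$, $\nu_1(c)<\nu_1(\pi)$ and $u$ a unit. This is $c$ times the unit $u+(\pi/c)d$.

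It follows that every element of $D$ outside $I=\bigcap_n\pi^nD$ is a unit times a nonzero element of $O$. Faithful flatness gives $I\cap O=0$. So $D/I$ is a valuation ring with the same group as $O$ and with residue field $L$. Composing its valuation with that of $L$ gives the required extension.
\end{proof}

\begin{prop}\label{dim2}
Suppose $\dim R\le2$, that $R$ contains a field, and that $k=k_\nu$ is algebraically closed. Then Theorem \ref{main} holds with $k[[t^\Gamma]]$ in place of $A_R$.
\end{prop}

\begin{proof}
We may assume $\Gamma\neq p\Gamma$. Then $p>1$, and $\hat R$ has only one coefficient field. We use resolution of excellent surfaces \cite{Li}, followed by blow-ups of points. After a local blow-up, $R$ is regular and finitely many prescribed elements of $K^*$ are units times Laurent monomials in a regular system of parameters. If $R$ then has dimension one, $\hat R=k[[t]]$ and we are done. Otherwise call the parameters $x,y$.

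Suppose $\Gamma$ has rational rank two. Then $\Gamma\simeq\Z^2$ by Abhyankar's theorem. Monomializing two elements whose values generate $\Gamma$, we may assume that $\nu(x),\nu(y)$ is a basis. Extend $\nu$ to the completion $k[[x,y]]$ by Proposition \ref{dim3}. A nonzero series is a finite sum of distinct monomials times units, and these monomials have distinct values. So the substitution $x=t^{\nu(x)}$, $y=t^{\nu(y)}$ induces $\nu$.

Suppose $\Gamma$ has rational rank one. Monomializing an element whose value is not in $p\Gamma$, we may assume $\nu(x)\notin p\Gamma$. Normalize $\nu(x)=1$. Then $\Gamma=\bigcup_i m_i^{-1}\Z$, where each $m_i$ is prime to $p$ and divides $m_{i+1}$. By Hensel's lemma the completion $\hat K$ contains
\[E=\bigcup_ik((x^{1/m_i})),\]
and it is an immediate extension of $E$. We identify $E$ with a subfield of $k((t^\Gamma))$ by $x=t$.

An extension of $E$ of degree $d$ is induced by an extension of degree $d$ of some $k((x^{1/m_i}))$, which is totally ramified. So its group contains $1/(dm_i)$. If it is immediate, $d$ is therefore prime to $p$, and $d=1$ by (M5). By (M4), $E(y)$ embeds in $k((t^\Gamma))$ over $E$, and so does its completion. That completion contains the image of $k[[x,y]]$ in $\hat K$, and hence contains $R$. By continuity, the resulting map on $k[[x,y]]$ is a substitution.
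\end{proof}

\begin{thebibliography}{99}

\bibitem{Ab} S. Abhyankar, \emph{On the valuations centered in a local domain}, Amer. J. Math. 78 (1956), 321--348.

\bibitem{CG} S. D. Cutkosky and L. Ghezzi, \emph{Completions of valuation rings}, arXiv:math/0310192.

\bibitem{EGA} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, premi\`ere partie}, Publ. Math. IH\'ES 20 (1964).

\bibitem{HOST} F. J. Herrera Govantes, M. A. Olalla Acosta, M. Spivakovsky and B. Teissier, \emph{Extending a valuation centered in a local domain to the formal completion}, arXiv:1007.4658.

\bibitem{Ka} I. Kaplansky, \emph{Maximal fields with valuations}, Duke Math. J. 9 (1942), 303--321.

\bibitem{Kr} W. Krull, \emph{Allgemeine Bewertungstheorie}, J. Reine Angew. Math. 167 (1932), 160--196.

\bibitem{Ku} F.-V. Kuhlmann, \emph{Value groups, residue fields, and bad places of rational function fields}, Trans. Amer. Math. Soc. 356 (2004), 4559--4600.

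\bibitem{Li} J. Lipman, \emph{Desingularization of two-dimensional schemes}, Ann. of Math. 107 (1978), 151--207.

\bibitem{Ma} H. Matsumura, \emph{Commutative ring theory}, Cambridge University Press, 1986.

\bibitem{Ne} B. H. Neumann, \emph{On ordered division rings}, Trans. Amer. Math. Soc. 66 (1949), 202--252.

\bibitem{Po} B. Poonen, \emph{Maximally complete fields}, Enseign. Math. 39 (1993), 87--106.

\bibitem{PP} P. Popescu-Pampu, \emph{An interview with Bernard Teissier}, arXiv:2603.14280.

\bibitem{SS} J.-C. San Saturnino, \emph{Th\'eor\`eme de Kaplansky effectif pour des valuations de rang 1 centr\'ees sur des anneaux locaux r\'eguliers et complets}, arXiv:1203.4283.

\bibitem{St} D. A. Stepanov, \emph{Universal valued fields and lifting points in local tropical varieties}, arXiv:1304.7726.

\bibitem{T1} B. Teissier, \emph{Valuations, deformations, and toric geometry}, arXiv:math/0303200.

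\bibitem{T2} B. Teissier, \emph{Overweight deformations of affine toric varieties and local uniformization}, arXiv:1401.5204.

\bibitem{T3} B. Teissier, \emph{On Kaplansky's embedding theorem}, arXiv:2509.06379.

\bibitem{Wa} S. Warner, \emph{Topological fields}, North-Holland, 1989.

\end{thebibliography}

\end{document}
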